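\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\def\F{{\mathbb F}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\cE{{\mathcal E}}
\def\cN{{\mathcal N}}
\def\cQ{{\mathcal Q}}
\def\cS{{\mathcal S}}
\def\x{{\mathbf x}}
\def\u{{\mathbf u}}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Cov}{Cov}

\title{Quasi-cyclic codes of fixed index and the Gilbert--Varshamov bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that binary quasi-cyclic codes of any fixed index $\ell\ge 2$ and any rate $k/\ell$ attain the asymptotic Gilbert--Varshamov bound for every odd circulant size $n$, up to a bounded loss in dimension. Earlier results for fixed index need hypotheses on the factorization of $T^n-1$. We also treat the other prime fields, and show that random double circulant codes attain the bound as $n$ runs through all primes. The main step is a power saving in the number of words of low weight and given linear complexity.
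\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be a prime, let $n\ge 2$ be coprime to $q$ and put
$$R=\F_q[T]/(T^n-1).$$
We identify $x=\sum_u x(u)T^u\in R$ with the word $(x(u))_{u\in\Z_n}$ and write $\wt(x)$ for its number of nonzero entries. A \emph{quasi-cyclic code} of index $\ell$ and circulant size $n$ is an $R$-submodule of $R^\ell$, regarded as a linear code of length $\ell n$. The basic examples are
\begin{equation}
\label{eq:CZ}
C_Z=\{(\u,Z\u) : \u\in R^k\},\qquad Z\in R^{(\ell-k)\times k},
\end{equation}
which have rate $k/\ell$. For $\ell=2$ and $k=1$ these are the \emph{double circulant codes} $C_z=\{(x,y) : y=zx\}$.

All logarithms and entropies in this paper are to base $q$. For $0\le\delta\le 1-1/q$ let
$$h(\delta)=\delta\log(q-1)-\delta\log\delta-(1-\delta)\log(1-\delta).$$
The Gilbert--Varshamov bound gives linear codes of rate $k/\ell$, length $\ell n$ and minimum distance greater than $\delta\ell n$ whenever
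\begin{equation}
\label{eq:GV}
h(\delta)<1-k/\ell .
\end{equation}
We are concerned with whether such codes can be taken quasi-cyclic when $\ell$ is fixed and $n$ is arbitrary.

The first result in this direction is due to Chen, Peterson and Weldon~\cite{CPW}, who showed in 1969 that binary double circulant codes attain~\eqref{eq:GV} if $n$ is a prime with primitive root $2$. Kasami~\cite{Kas} obtained a slightly weaker bound for powers of suitable primes, and Chepyzhov~\cite{Che} reached~\eqref{eq:GV} for certain infinite families of lengths. Bazzi and Mitter~\cite{BM} showed that at rate $1/2$ it suffices for every irreducible factor of $T^n-1$ other than $T-1$ to have degree much larger than $\log n$, which is true for almost all primes $n$. Gaborit and Z\'emor~\cite{GZ} improved the Gilbert--Varshamov bound by a factor of order $n$ for lengths of Kasami's type. In the opposite regime, where $n$ is fixed and $\ell\to\infty$, the problem was solved by Fan and Lin~\cite{FL}. The distance of codes of this kind with highly split moduli also matters in cryptography, see~\cite{BCCD}.

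To our knowledge, every earlier proof of~\eqref{eq:GV} for fixed index restricts the factorization of $T^n-1$. The reason is visible for $q=\ell=2$. One sorts the pairs $(x,y)$ of low weight by the cyclic code they generate. A cyclic code of dimension $d$ has at most $2^{h(\delta)d}$ words of weight at most $\delta n$, and this leads to the sum
\begin{equation}
\label{eq:union}
\sum_{Q\mid T^n-1}2^{(2h(\delta)-1)\deg Q}.
\end{equation}
If $n=2^m-1$, then~\eqref{eq:union} exceeds $\exp(n^{2h(\delta)-o(1)})$, so it is of no use for any $\delta>0$.

We avoid this loss by estimating the cyclic codes of a given dimension together. Call a word biased if its symbols are noticeably far from equidistributed. We first show that all cyclic codes of dimension $d$ contain only $q^{d+o(d)}$ biased words in total. For this we pass to the dual codes and use that a nonzero vector of short support lies in few of them, a device which Konyagin~\cite{Kon} and Kerr~\cite{Ker} apply to families of lattices. We then show that a cyclic code with many words of low weight has many more biased words, obtained as sums of shifts. Here we follow the growth of entropy one position at a time, in the manner of Lindenstrauss, Meiri and Peres~\cite{LMP} and Hochman~\cite{Hoc}. The shifts must spread out the entropy while preserving the bias, and an inequality of Kneser--Pollard type shows that both can be achieved.

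\section{Main results}

Throughout, $p$ is the least prime factor of $n$, the integers $k,\ell$ satisfy $1\le k<\ell$, and
$$s=\ell-k,\qquad \beta(\delta)=\frac{q\delta}{q-1}.$$
By concavity, $\beta(\delta)\le h(\delta)$. We consider $0<\delta<1-1/q$ and $0<\gamma<1$ such that
\begin{equation}
\label{eq:cond}
\ell h(\delta)\le s-\gamma\qquad\text{and}\qquad \ell\beta(\delta)+\frac1p\le s-\gamma .
\end{equation}
Implied constants in this section depend only on $q$, $\ell$ and $\gamma$.

\begin{theorem}
\label{thm:exist}
There is a constant $K=K(q,\ell,\gamma)$ with the following property. If~\eqref{eq:cond} holds, then there is a quasi-cyclic code $C\subseteq R^\ell$ of dimension at least $kn-K$ and minimum distance greater than $\delta\ell n$. If also $p>K$, then $C$ may be taken of the form~\eqref{eq:CZ}, with dimension exactly $kn$.
\end{theorem}

The first condition in~\eqref{eq:cond} is the Gilbert--Varshamov condition. Over $\F_2$ and $\F_3$ the second is redundant.

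\begin{cor}
\label{cor:exist}
Let $q=2$ or $q=3$ and suppose $h(\delta)<1-k/\ell$. For every $n$ coprime to $q$ there is a quasi-cyclic code over $\F_q$ of index $\ell$, length $\ell n$, dimension at least $kn-O_{\ell,\delta}(1)$ and minimum distance greater than $\delta\ell n$. The same holds for any fixed prime $q$, provided $p$ exceeds a constant depending only on $q$.
\end{cor}

We turn to random codes. Let
$$\sigma(n)=\sum_{P}q^{-\deg P},$$
where $P$ runs over the monic irreducible factors of $T^n-1$ other than $T-1$. We call $\x=(x_1,\dots,x_\ell)\in R^\ell$ \emph{blockwise constant} if each $x_i$ is a constant word.

\begin{theorem}
\label{thm:random}
Suppose~\eqref{eq:cond} holds, put $c=\gamma^2/8$ and choose $Z\in R^{s\times k}$ uniformly at random. With probability
$$1-O\left(\sigma(n)+p^{-c}\right),$$
every word of $C_Z$ of weight at most $\delta\ell n$ is blockwise constant. If $s=1$, and in particular for double circulant codes, the minimum distance of $C_Z$ is then greater than $\delta\ell n$.
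\end{theorem}

For prime $n$, all the $P$ above have the same degree $m$ and $q^m>n$, so $\sigma(n)\le 1/m\le 1/\log n$. Hence random double circulant codes attain~\eqref{eq:GV} with probability tending to $1$ as $n$ runs through all primes. The same is true for $q=2$ and $n=2^m-1$ with $m$ prime, since then $\sigma(n)\le 1/m$ and $p>m$.

Both theorems follow from a counting result. For $x\in R$ let $D(x)$ be the monic polynomial of least degree with $D(x)x=0$. It is the product of the irreducible $P\mid T^n-1$ such that $x\not\equiv 0\bmod P$, and its degree is the linear complexity of $x$. For $\x\in R^\ell$ let $D(\x)$ be the least common multiple of $D(x_1),\dots,D(x_\ell)$. We call $\x$ \emph{admissible} if each irreducible factor $P\ne T-1$ of $D(\x)$ divides $D(x_i)$ for at least $s+1$ values of $i$.

\begin{theorem}
\label{thm:count}
Suppose~\eqref{eq:cond} holds and put $c=\gamma^2/8$. Let $W_d$ be the number of admissible $\x\in R^\ell$ with $\wt(\x)\le\delta\ell n$ and $\deg D(\x)=d$. Then, uniformly in $n$ and $d\ge1$,
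$$W_d\ll q^{(s-c)d}.$$
\end{theorem}

If $n$ has small divisors, a random code may contain light words of short period. For example, if $q=2$ and $11\mid n$, then $z\equiv1\bmod T^{11}-1$ with probability bounded below, and in that case $C_z$ has relative distance at most $1/11<h^{-1}(1/2)$. For invertible circulants, short periods are the only obstruction.

\begin{cor}
\label{cor:period}
Let $\ell=2$ and $k=1$, suppose~\eqref{eq:cond} holds and let $z$ be a uniformly random unit of $R$. For $L\ge2$, the probability that $C_z$ contains a word of weight at most $2\delta n$ and least period at least $L$ is $O(L^{-c/2})$.
\end{cor}

Our argument does not cover fields of nonprime order or the case $q\mid n$. For large $q$ and small $p$ the second condition in~\eqref{eq:cond} can be stronger than the first. We also do not know whether the loss $K$ can be removed when $p$ is small.

\section{Background on recurrences, entropy and sumsets}

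Let $\psi(a)=\exp(2\pi i a/q)$ for $a\in\F_q$. For a monic divisor $Q$ of $T^n-1$ of degree $d$, define the cyclic code
$$I_Q=\{x\in R: Qx=0\}.$$
It is generated by $(T^n-1)/Q$ and has $q^d$ elements. Its words satisfy a linear recurrence of order $d$, so each is determined by any $d$ consecutive entries. For a random word $Y$ put
$$H_j(Y,u)=H\big(Y(u)\mid Y(u-1),\dots,Y(u-j)\big)\in[0,1].$$
If $Y$ takes values in $I_Q$, then the chain rule, averaged over all windows of length $d$, gives
\begin{equation}
\label{eq:chain}
H(Y)=\sum_{j=0}^{d-1}\frac1n\sum_{u\in\Z_n}H_j(Y,u).
\end{equation}
If $\wt(Y)\le\delta n$ always, where $\delta\le1-1/q$, then concavity of entropy gives
\begin{equation}
\label{eq:symbol}
\frac1n\sum_{u\in \Z_n}H(Y(u))\le h(\delta).
\end{equation}

Our first lemma is a variant of the standard weight bound for cyclic codes, see~\cite{BM,Pir}.

\begin{lemma}
\label{lem:window}
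For $0\le\delta\le1-1/q$, at most $q^{2h(\delta)d}$ words $x\in R$ satisfy $\wt(x)\le\delta n$ and $\deg D(x)\le d$.
\end{lemma}

\begin{proof}
Let $X$ be uniform on the set of such words. The difference of two of them has linear complexity at most $2d$, so $X$ is determined by $X(1),\dots,X(2d)$. The set is invariant under shifts, so~\eqref{eq:symbol} gives $H(X(u))\le h(\delta)$ for every $u$. Hence $H(X)\le 2dh(\delta)$.
\end{proof}

We use the divisor bound in $\F_q[T]$: for every $\eta>0$, the number $\tau(F)$ of monic divisors of a nonzero polynomial $F$ satisfies
\begin{equation}
\label{eq:divisor}
\tau(F)\ll_{q,\eta}q^{\eta\deg F}.
\end{equation}
We also need the following case of Shearer's inequality~\cite{CGFS}.

\begin{lemma}
\label{lem:shearer}
Let $\cS$ be a finite set of tuples indexed by a finite set $\cE$. Let $\cE_1,\dots,\cE_m\subseteq\cE$ cover every index at least twice, and let $\cS_i$ be the projection of $\cS$ to the indices in $\cE_i$. Then $|\cS|^2\le\prod_i|\cS_i|$.
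\end{lemma}

The next inequality is a slightly weakened form of a result of Green and Ruzsa~\cite[Proposition~6.1]{GR}, and it also follows from the main theorem of Grynkiewicz~\cite{Gry}. Note that $n/p$ is the size of the largest proper subgroup of $\Z_n$.

\begin{lemma}
\label{lem:pollard}
Let $J,B\subseteq\Z_n$ and put $r(w)=|\{t\in B: w+t\in J\}|$. For every integer $1\le v\le\min(|J|,|B|)$,
$$\sum_{w\in\Z_n}\min(r(w),v)\ge v\min\left(n,\ |J|+|B|-\frac np-2v\right).$$
\end{lemma}

\begin{lemma}
\label{lem:sum}
For $0<\eta<1$ there is an integer $m_0=m_0(q,\eta)$ with the following property. Let $(\xi_\mu,F_\mu)$, $1\le\mu\le m_0$, be independent pairs of finitely valued random variables with $\xi_\mu\in\F_q$ and $H(\xi_\mu\mid F_\mu)\ge\eta$. Then
$$H(\xi_1+\dots+\xi_{m_0}\mid F_1,\dots,F_{m_0})\ge1-\eta.$$
\end{lemma}

\begin{proof}
For a distribution $\pi$ on $\F_q$ write $\widehat\pi(\lambda)=\sum_a\pi(a)\psi(\lambda a)$. As $q$ is prime, $|\widehat\pi(\lambda)|=1$ for some $\lambda\neq0$ only if $\pi$ is a point mass. By compactness there is $0<\rho<1$, depending on $q$ and $\eta$, such that $H(\pi)\ge\eta/2$ implies $|\widehat\pi(\lambda)|^2\le1-\rho$ for all $\lambda\ne0$. With probability at least $\eta/2$, the law of $\xi_\mu$ given $F_\mu$ has entropy at least $\eta/2$. By independence, the law $\pi$ of the sum given $F_1,\dots,F_{m_0}$ therefore satisfies
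$$\E|\widehat\pi(\lambda)|^2\le(1-\rho\eta/2)^{m_0},\qquad\lambda\ne0.$$
Since
$$H(\pi)\ge-\log\sum_a\pi(a)^2=1-\log\Big(1+\sum_{\lambda\ne0}|\widehat\pi(\lambda)|^2\Big),$$
the result follows for large $m_0$ by Jensen's inequality.
\end{proof}

Finally we need a version of the principle that conditioning on a few entries removes most pairwise correlations, due to Montanari~\cite{Mon} and Raghavendra and Tan~\cite{RT}. We write $\Cov(f,g)=\E f\overline g-\E f\,\overline{\E g}$.

\begin{lemma}
\label{lem:pin}
Let $0<\nu<1$. Every nonempty $A\subseteq R$ has a subset $A'$ with $|A'|\gg_{q,\nu}|A|$ such that, for $X$ uniform on $A'$,
\begin{equation}
\label{eq:pin}
\frac1{n^2}\sum_{u,v\in\Z_n}\big|\Cov\big(\psi(X(u)),\psi(X(v))\big)\big|\le\nu.
\end{equation}
\end{lemma}

\begin{proof}
Let $X$ be uniform on $A$ and put
$$\Phi(A)=\frac1n\sum_u|\E\psi(X(u))|^2\in[0,1].$$
If~\eqref{eq:pin} fails, then for some $v$ the mean over $u$ of the squared modulus of the covariance exceeds $\nu^2$. By the Cauchy--Schwarz inequality, this squared modulus is at most the variance of $\E[\psi(X(u))\mid X(v)]$. Writing $A_a=\{x\in A:x(v)=a\}$, we obtain
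$$\sum_{a:\,A_a\neq\emptyset}\frac{|A_a|}{|A|}\Phi(A_a)\ge\Phi(A)+\nu^2.$$
The terms with $|A_a|<\nu^2|A|/(2q)$ contribute at most $\nu^2/2$. Hence some $a$ satisfies $|A_a|\ge\nu^2|A|/(2q)$ and $\Phi(A_a)\ge\Phi(A)+\nu^2/2$. We replace $A$ by $A_a$ and repeat. The process stops after at most $2/\nu^2$ steps.
\end{proof}

\section{Biased words in cyclic codes}

For $y\in R$ and $0<\theta<1$ define
$$b(y)=\frac1n\sum_{u\in\Z_n}\psi(y(u)),\qquad N_\theta(Q)=|\{y\in I_Q:|b(y)|\ge\theta\}|.$$
The zero word shows that $N_\theta(Q)\ge1$. We first bound $N_\theta(Q)$ from above on average.

\begin{lemma}
\label{lem:upper}
For $\eta>0$ and $d\ge1$ we have
$$\sum_{\substack{Q\mid T^n-1\\ \deg Q=d}}N_\theta(Q)\ll_{q,\theta,\eta}q^{(1+\eta)d}.$$
\end{lemma}

\begin{proof}
Choose $\alpha>0$ with $\theta^{-2\alpha}\le q^{\eta/2}$, and then an integer $L_0\ge3$ with $(e/L_0)^\alpha\le1/q$. Put $m=\lceil\alpha d\rceil$, $L=L_0m$ and
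$$b_L(y)=\frac1L\sum_{u=0}^{L-1}\psi\big((T^uy)(0)\big).$$
We allow $L>n$. The mean of $b_L(T^vy)$ over $v\in\Z_n$ is $b(y)$. Since $I_Q$ is invariant under shifts, convexity gives
$$\theta^{2m}N_\theta(Q)\le\sum_{y\in I_Q}|b(y)|^{2m}\le\sum_{y\in I_Q}|b_L(y)|^{2m}.$$
Let $u_1,\dots,u_{2m}$ be independent and uniform on $\{0,\dots,L-1\}$, and put
$$S=T^{u_1}+\dots+T^{u_m}-T^{u_{m+1}}-\dots-T^{u_{2m}}\in\F_q[T].$$
Then $|b_L(y)|^{2m}=\E\psi((Sy)(0))$. By shift invariance, the linear form $y\mapsto(Sy)(0)$ vanishes on $I_Q$ exactly when $SI_Q=0$, that is, when $Q\mid S$. Therefore
\begin{equation}
\label{eq:dual}
N_\theta(Q)\le\theta^{-2m}q^d\,\P(Q\mid S).
\end{equation}
If $S=0$ in $\F_q[T]$, then no value occurs exactly once among the $u_i$, so they take at most $m$ values. Hence
$$\P(S=0)\le\binom Lm\left(\frac mL\right)^{2m}\le\left(\frac e{L_0}\right)^m\le q^{-d}.$$
There are at most $q^d$ choices of $Q$, and a nonzero $S$ has degree less than $L\ll d$. By~\eqref{eq:divisor},
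$$\sum_Q\P(Q\mid S)\le1+\max_{S\ne0}\tau(S)\ll q^{\eta d/2}.$$
As $\theta^{-2m}\ll q^{\eta d/2}$, summing~\eqref{eq:dual} over $Q$ proves the lemma.
\end{proof}

We next bound $N_\theta(Q)$ from below for each individual $Q$.

\begin{lemma}
\label{lem:lower}
For $0<\eta<1/3$ there is $\theta=\theta(q,\ell,\eta)\in(0,1)$ with the following property. Let $n\ge1/\eta$, let $0<\eps<1$, let $s'\ge1$ be an integer and let $\cN$ be a nonempty set of at most $\ell$ indices. For $i\in\cN$ let $\delta_i\ge0$, and suppose that $\beta_i=\beta(\delta_i)$ and $h_i=h(\delta_i)$ satisfy
\begin{equation}
\label{eq:hyp}
\beta_i\le1-3\eta,\qquad\sum_{i\in\cN}h_i\le s'-\eps,\qquad\sum_{i\in\cN}\beta_i+\frac1p\le s'-\eps.
\end{equation}
Let $Q\mid T^n-1$ have degree $d\ge 1$ and put $A_i=\{x\in I_Q:\wt(x)\le\delta_in\}$. Then
$$\prod_{i\in\cN}|A_i|\ll_{q,\ell,\eta}q^{11\ell\eta d}\times
\begin{cases}N_\theta(Q)^{1-\eps}&\text{if }s'=1,\\ q^{(s'-1-\eps)d}N_\theta(Q)&\text{if }s'\ge2.\end{cases}$$
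\end{lemma}

\begin{proof}
Let $m_0$ be as in Lemma~\ref{lem:sum}. Choose $m$ so that $m$ independent trials, each succeeding with probability $\eta^2$, give at least $m_0$ successes with probability at least $1-\eta$. Put
$$\theta=\frac{\eta^{3\ell m+1}}2,\qquad\nu=\frac{\eta\theta^2}{2\ell m}.$$

\emph{Step 1: locating the bias and the entropy.} For $x\in A_i$,
$$\frac1{q-1}\sum_{\lambda\in\F_q^*}b(\lambda x)=1-\frac q{q-1}\cdot\frac{\wt(x)}n\ge1-\beta_i.$$
Since $A_i$ is invariant under $\F_q^*$, at least $|A_i|/(q-1)$ of its words satisfy $\operatorname{Re}b(x)\ge1-\beta_i$. Apply Lemma~\ref{lem:pin} to the set of these words and let $X_i$ be uniform on the resulting subset. Then $X_i$ satisfies~\eqref{eq:pin} and $\log|A_i|\le H(X_i)+O(1)$. Define
$$b_i(u)=\E\psi(X_i(u)),\qquad B_i=\{u\in\Z_n:|b_i(u)|\ge\eta\}.$$
The mean of $\operatorname{Re}b_i(u)$ is at least $1-\beta_i$, so
\begin{equation}
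\label{eq:B}
|B_i|\ge(1-\beta_i-\eta)n\ge2\eta n.
\end{equation}
For $0\le j<d$ define
$$g_{i,j}=\frac1n\sum_{u\in\Z_n}H_j(X_i,u),\qquad J_{i,j}=\{u\in\Z_n:H_j(X_i,u)\ge\eta\}.$$
By~\eqref{eq:symbol} and the bound $H_j\le1$,
\begin{equation}
\label{eq:J}
g_{i,j}\le h_i,\qquad|J_{i,j}|\ge(g_{i,j}-\eta)n,
\end{equation}
and by~\eqref{eq:chain},
\begin{equation}
\label{eq:size}
\sum_{i\in\cN}\log|A_i|\le\sum_{j=0}^{d-1}\sum_{i\in\cN}g_{i,j}+O(1).
\end{equation}
Finally, put
$$G_{i,j}=\big\{w\in\Z_n:|\{t\in B_i:w+t\in J_{i,j}\}|\ge\eta^2n\big\},\qquad\Lambda_j=\max_{i\in\cN}\frac{|G_{i,j}|}n.$$

\emph{Step 2: a sumset estimate.} We claim that for every $j$,
\begin{equation}
\label{eq:depth}
\sum_{i\in\cN}g_{i,j}\le\max(0,\ s'-1-\eps+\Lambda_j)+7\ell\eta.
\end{equation}
We drop $j$ from the notation. The claim is clear if $g_i<2\eta$ for all $i$.

If $g_i\ge\beta_i+3\eta$ for some $i$, then $|J_i|+|B_i|\ge(1+\eta)n$ by~\eqref{eq:B} and~\eqref{eq:J}. Every translate of $B_i$ then meets $J_i$ in at least $\eta n$ points, so $\Lambda=1$. The claim follows from $\sum g_i\le\sum h_i\le s'-\eps$.

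It remains to treat the case where $g_i<\beta_i+3\eta$ for all $i$ and $g_a\ge2\eta$ for some $a\in\cN$. Both $J_a$ and $B_a$ have at least $v=\lceil\eta n\rceil$ elements, and $v\le2\eta n$. Lemma~\ref{lem:pollard} gives
$$v|G_a|+\eta^2n^2\ge vn\min\left(1,\ g_a+1-\beta_a-\frac1p-6\eta\right).$$
The second entry of the minimum is the smaller one, since $g_a<\beta_a+3\eta$. Dividing by $vn$, we get
$$g_a\le\Lambda-1+\beta_a+\frac1p+7\eta.$$
Adding the inequalities $g_i<\beta_i+3\eta$ for $i\ne a$ and using~\eqref{eq:hyp} proves~\eqref{eq:depth}.

\emph{Step 3: a sum of shifts with large entropy.} Let $M=m|\cN|\le\ell m$. For $i\in\cN$ and $1\le\mu\le m$ let $X_{i,\mu}$ and $X'_{i,\mu}$ be copies of $X_i$, all $2M$ of them independent. For $t=(t_{i,\mu})\in\Z_n^M$ define a random word $Y_t\in I_Q$ by
$$Y_t(w)=\sum_{i,\mu}\big(X_{i,\mu}(w+t_{i,\mu})-X'_{i,\mu}(w+t_{i,\mu})\big).$$
We select $t$ by a form of dependent random choice~\cite{Gow}, taking the $t_{i,\mu}$ independent and uniform on $B_i$. Entropies are always computed for fixed $t$.

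Fix $i$, $j$ and $w\in G_{i,j}$. The $m$ events $w+t_{i,\mu}\in J_{i,j}$ are independent, and each has probability at least $\eta^2$. With probability at least $1-\eta$ we can therefore select $m_0$ indices $\mu$ for which they occur. In that case, condition on the entries
$$X_{i,\mu}(w+t_{i,\mu}-1),\dots,X_{i,\mu}(w+t_{i,\mu}-j)$$
of the selected copies, and on the whole of every other copy. These data determine $Y_t(w-1),\dots,Y_t(w-j)$, so Lemma~\ref{lem:sum} gives $H_j(Y_t,w)\ge1-\eta$. For each $j$ we use the index $i$ that attains $\Lambda_j$. Then~\eqref{eq:chain} gives
\begin{equation}
\label{eq:meanH}
\E_tH(Y_t)\ge(1-\eta)^2\sum_{j=0}^{d-1}\Lambda_j\ge\sum_{j=0}^{d-1}\Lambda_j-2\eta d.
\end{equation}

Next let
$$U(t)=\{w\in\Z_n:w+t_{i,\mu}\in B_i\text{ for all }i,\mu\}.$$
Simultaneous translation of all coordinates splits $\Z_n^M$ into $n^{M-1}$ orbits, and the orbit of $t$ meets $\prod_iB_i^m$ in exactly $|U(t)|$ points. So at most $\eta^{M+1}n^M$ points $t\in\prod_iB_i^m$ have $|U(t)|\le\eta^{M+1}n$. By~\eqref{eq:B} these have total probability at most $\eta$. Since $0\le H(Y_t)\le d$, it follows from~\eqref{eq:meanH} that we can fix $t$ with
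\begin{equation}
\label{eq:goodt}
|U(t)|>\eta^{M+1}n,\qquad H(Y_t)\ge\sum_{j=0}^{d-1}\Lambda_j-3\eta d.
\end{equation}

\emph{Step 4: the sum is biased.} Write $Y=Y_t$. The quantity
$$\E\psi(Y(w))=\prod_{i,\mu}|b_i(w+t_{i,\mu})|^2$$
is nonnegative, and it is at least $\eta^{2M}$ for $w\in U(t)$. Hence $\E b(Y)\ge\eta^{3M+1}\ge2\theta$. By independence, $\Cov(\psi(Y(w)),\psi(Y(w')))$ is a difference of two products, each of $2M$ factors of modulus at most $1$. Replacing the factors one at a time, we bound its modulus by
$$2\sum_{i,\mu}\big|\Cov\big(\psi(X_i(w+t_{i,\mu})),\psi(X_i(w'+t_{i,\mu}))\big)\big|.$$
Averaging over $w,w'$ and using~\eqref{eq:pin}, we see that $b(Y)$ has variance at most $2M\nu\le\eta\theta^2$. By Chebyshev's inequality, $|b(Y)|\ge\theta$ with probability at least $1-\eta$. Conditioning on whether this event occurs gives
$$H(Y)\le1+\log N_\theta(Q)+\eta d,$$
and so by~\eqref{eq:goodt}
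\begin{equation}
\label{eq:Lambda}
\sum_{j=0}^{d-1}\Lambda_j\le\log N_\theta(Q)+4\eta d+1.
\end{equation}

If $s'=1$, the maximum in~\eqref{eq:depth} is at most $(1-\eps)\Lambda_j$, because $0\le\Lambda_j\le1$. If $s'\ge2$, it equals $s'-1-\eps+\Lambda_j$. In both cases the lemma follows from~\eqref{eq:size}, \eqref{eq:depth} and~\eqref{eq:Lambda}.
\end{proof}

\section{Proof of Theorem~\ref{thm:count}}

Put
$$\eps=\frac\gamma2,\qquad\eta=\frac{\eps^2}{24\ell},$$
and let $\theta$ be given by Lemma~\ref{lem:lower}. Since $W_d=0$ for $d>n$, we may assume $n\ge1/\eta$.

Choose $\zeta=\zeta(q,\eta)>0$ so that $h$ and $\beta$ vary by at most $\eta$ on subintervals of $[0,1-1/q]$ of length $\zeta$. Let $\x$ be counted by $W_d$. Round $\wt(x_i)/n$ up to a multiple of $\zeta$, and let $\delta_i$ be the minimum of the result and $1-1/q$. There are $O(1)$ possible tuples $(\delta_1,\dots,\delta_\ell)$, so it suffices to bound the number $W$ of words $\x$ which give one fixed tuple.

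Write $h_i=h(\delta_i)$ and $\beta_i=\beta(\delta_i)$. The functions $h$ and $\beta$ are concave and increasing on $[0,1-1/q]$, so~\eqref{eq:cond} gives
$$\sum_{i=1}^\ell h_i\le s-\gamma+\ell\eta,\qquad\sum_{i=1}^\ell\beta_i+\frac1p\le s-\gamma+\ell\eta.$$
Let
$$\cN=\{i:\beta_i\le1-3\eta\},\qquad f=\ell-|\cN|,\qquad s'=s-f.$$
For $i\notin\cN$ we have $h_i\ge\beta_i>1-3\eta$. Removing these terms and using $4\ell\eta\le\eps$, we obtain~\eqref{eq:hyp}. In particular $s'\ge\eps$, so $s'\ge1$ and $\cN$ is nonempty. For $i\in\cN$ we have $\delta_i<1-1/q$, and hence $\wt(x_i)\le\delta_in$.

Let $\cQ$ be the set of polynomials $D(\x)$ for the words $\x$ under consideration. If $D(\x)=Q$, then every $x_i$ lies in $I_Q$. Therefore
\begin{equation}
\label{eq:W}
W\le q^{fd}\sum_{Q\in\cQ}\prod_{i\in\cN}|\{x\in I_Q:\wt(x)\le\delta_in\}|.
\end{equation}
If $s'\ge2$, then Lemmas~\ref{lem:upper} and~\ref{lem:lower} give
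\begin{equation}
\label{eq:case2}
W\ll q^{(s-1-\eps+11\ell\eta)d}\sum_{Q\in\cQ}N_\theta(Q)\ll q^{(s-\eps+12\ell\eta)d}.
\end{equation}

Now suppose $s'=1$, so that $f=s-1$. In this case we also need a bound for $|\cQ|$. By admissibility, each irreducible factor $P\ne T-1$ of $D(\x)$ divides $D(x_i)$ for at least two $i\in\cN$. Let $\cE$ be the family of subsets of $\cN$ with at least two elements. For $E\in\cE$ let $Q_E$ be the product of the irreducible factors $P\neq T-1$ of $D(\x)$ such that
$$\{i\in\cN:P\mid D(x_i)\}=E.$$
Then $D(\x)$ equals $\prod_EQ_E$ up to a factor $T-1$. So $|\cQ|\le2|\cS|$, where $\cS$ is the set of tuples $(Q_E)_{E\in\cE}$ that arise.

For $i\in\cN$ let $\cS_i$ be the projection of $\cS$ to the indices $E$ containing $i$. Each entry of a tuple in $\cS_i$ divides $D(x_i)$, which has degree at most $d$. By Lemma~\ref{lem:window} and~\eqref{eq:divisor}, we have $|\cS_i|\ll q^{(2h_i+\eta)d}$. Lemma~\ref{lem:shearer} and~\eqref{eq:hyp} now give
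$$|\cQ|\ll\prod_{i\in\cN}q^{(h_i+\eta)d}\le q^{(1-\eps+\ell\eta)d}.$$
By H\"older's inequality and Lemma~\ref{lem:upper},
$$\sum_{Q\in\cQ}N_\theta(Q)^{1-\eps}\le|\cQ|^\eps\Big(\sum_{Q\in\cQ}N_\theta(Q)\Big)^{1-\eps}\ll q^{(1-\eps^2+\ell\eta)d}.$$
Together with~\eqref{eq:W} and Lemma~\ref{lem:lower}, this gives
\begin{equation}
\label{eq:case1}
W\ll q^{(s-\eps^2+12\ell\eta)d}.
\end{equation}
Since $\eps^2-12\ell\eta=\eps^2/2=c$, the theorem follows from~\eqref{eq:case2} and~\eqref{eq:case1}.

\section{Random quasi-cyclic codes}

Since $T^n-1$ is squarefree, $R$ is the product of the fields $\F_q[T]/(P)$ over its irreducible factors $P$. A matrix $Z\in R^{s\times k}$ is therefore specified by its reductions $Z_P$, which may be chosen freely. A root of $P\ne T-1$ has multiplicative order at least $p$, so
\begin{equation}
\label{eq:degP}
q^{\deg P}>p\qquad\text{for }P\ne T-1.
\end{equation}
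Also, $\x$ is blockwise constant exactly when $D(\x)\mid T-1$. We call $Z_P$ \emph{good} if all its square submatrices are nonsingular.

\begin{lemma}
\label{lem:local}
With notation as above, the following hold.
\begin{enumerate}
\item[(i)] If $\x\in C_Z$ and $Z_P$ is good for every irreducible factor $P\ne T-1$ of $D(\x)$, then $\x$ is admissible.
\item[(ii)] A uniformly random $Z_P$ fails to be good with probability at most $\ell2^\ell q^{-\deg P}$.
\item[(iii)] Let $\x=(\u,\u')\in R^k\times R^s$ and $P\mid D(\x)$. For uniformly random $Z_P$, the congruence $\u'\equiv Z_P\u\bmod P$ has probability at most $q^{-s\deg P}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $Z_P$ is good, then its graph is a maximum distance separable code~\cite[Chapter~11]{MS}, so each nonzero word of the graph has at least $s+1$ nonzero coordinates. This gives (i). There are fewer than $2^\ell$ minors, each a nonzero polynomial of degree at most $\ell$ in the entries, so (ii) follows from the Schwartz--Zippel lemma. In (iii), if $\u\not\equiv0\bmod P$ then $Z_P\u$ is uniformly distributed. Otherwise $\u'\not\equiv0\bmod P$ and the probability is zero.
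\end{proof}

\section{Proof of Theorem~\ref{thm:exist}}

By Theorem~\ref{thm:count} we can choose $d_0=d_0(q,\ell,\gamma)\ge2$ so that
\begin{equation}
\label{eq:d0}
\ell2^\ell q^{-d_0}\le\frac12,\qquad2^{1/d_0}\le q^{c/2},\qquad q^s\sum_{d\ge d_0}W_d\,q^{(c/2-s)d}<1.
\end{equation}
The space $\F_q^\ell$ has at most $q^{\ell h(\delta)}<q^s$ vectors of weight at most $\delta\ell$, and each nonzero one lies on the graph of a random $Z_{T-1}$ with probability at most $q^{-s}$. We may therefore fix $Z_{T-1}$ so that its graph has minimum distance greater than $\delta\ell$. Since $q\nmid n$, every nonzero blockwise constant word of $C_Z$ then has weight greater than $\delta\ell n$.

For $\deg P\ge d_0$, choose the $Z_P$ independently and uniformly among the good matrices. Call the remaining factors $P\ne T-1$ \emph{small}, and put $Z_P=0$ for them. Let $C$ consist of the words of $C_Z$ which vanish modulo every small $P$. This is a quasi-cyclic code. The degrees of the small factors sum to less than $q^{d_0}$, so
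$$\dim C\ge kn-K,\qquad K=\ell q^{d_0}.$$
If $p>K$, then there are no small factors by~\eqref{eq:degP}, and $C=C_Z$.

Let $\x\in R^\ell$ be a word which is not blockwise constant and which lies in $C$ with positive probability. Then $D(\x)$ has no small factor, $d=\deg D(\x)\ge d_0$, and $\x$ is admissible by Lemma~\ref{lem:local}(i). Apart from $T-1$, the polynomial $D(\x)$ has at most $d/d_0$ irreducible factors, and their total degree is at least $d-1$. By Lemma~\ref{lem:local}(ii), (iii) and~\eqref{eq:d0},
$$\P(\x\in C)\le2^{d/d_0}q^{-s(d-1)}\le q^sq^{(c/2-s)d}.$$
By the last inequality in~\eqref{eq:d0}, the expected number of such words in $C$ of weight at most $\delta\ell n$ is less than $1$. For some choice of $Z$ there are none, and then $C$ has the required distance.

\section{Proof of Theorem~\ref{thm:random}}

By Lemma~\ref{lem:local}(ii), with probability $1-O(\sigma(n))$ the matrix $Z_P$ is good for every $P\ne T-1$. In that case every word of $C_Z$ is admissible.

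Let $\x$ be a word which is not blockwise constant, and let $d=\deg D(\x)$. Then $q^d>p$ by~\eqref{eq:degP}, and $\P(\x\in C_Z)\le q^{-sd}$ by Lemma~\ref{lem:local}(iii). By Theorem~\ref{thm:count}, the probability that $C_Z$ contains an admissible word of this kind of weight at most $\delta\ell n$ is at most
$$\sum_{q^d>p}W_d\,q^{-sd}\ll p^{-c}.$$
This proves the first assertion. If $s=1$, then $\delta\ell\le\ell\beta(\delta)<1$, while a nonzero blockwise constant word has weight at least $n$. This proves the second.

\section{Proof of Corollary~\ref{cor:exist}}

Let $h^{-1}:[0,1]\to[0,1-1/q]$ be the inverse of $h$ and put
$$\phi(y)=y-\beta(h^{-1}(y)).$$
The function $\phi$ is strictly concave and vanishes at $0$ and $1$. Hence $\phi(1/2)>0$ and $\phi(y)\ge2\phi(1/2)\min(y,1-y)$. Since $1\le s\le\ell-1$ and $\delta<h^{-1}(s/\ell)$,
$$\ell\beta(\delta)<s-\ell\phi(s/\ell)\le s-2\phi(1/2).$$
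So there is $\gamma=\gamma(q,k,\ell,\delta)>0$ such that~\eqref{eq:cond} holds for all $n$ with
\begin{equation}
\label{eq:p}
p\ge\frac1{2\phi(1/2)}.
\end{equation}
The right-hand side depends only on $q$, and Theorem~\ref{thm:exist} gives the last assertion of the corollary.

For $q=2$ we have $h(1/8)>0.54$ and $\beta(1/8)=1/4$. For $q=3$ we have $h(1/6)>0.51$ and $\beta(1/6)=1/4$. In both cases $\phi(1/2)>1/4$, so~\eqref{eq:p} holds for every $n$.

\section{Proof of Corollary~\ref{cor:period}}

Since $z$ is a unit, $D(zx)=D(x)$, so every word of $C_z$ is admissible. Let $\x\in R^2$, and let $Q=D(\x)$ have degree $d$. By~\eqref{eq:divisor},
$$\P(\x\in C_z)\le\prod_{P\mid Q}\frac1{q^{\deg P}-1}\le\tau(Q)q^{-d}\ll q^{(c/2-1)d}.$$
All shifts of $\x$ lie in $R\x$, which has $q^d$ elements, so the least period of $\x$ is at most $q^d$. By Theorem~\ref{thm:count}, the probability in question is
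$$\ll\sum_{q^d\ge L}W_d\,q^{(c/2-1)d}\ll L^{-c/2}.$$

\end{document}
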